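\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Odd}{\operatorname{Odd}}
\newcommand{\Even}{\operatorname{Even}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}
\title[Compact operators mapping into Sobolev couples]{Compact operators mapping into Sobolev couples: $W^{1,\infty}$ fails the approximation property.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Calder\'on's theorem on the interpolation of compact operators requires the range couple to satisfy an approximation condition.

\noindent
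Can that condition hold when the compact endpoint is the Sobolev space $W^{k,\infty}$? More simply, does the space of Lipschitz functions on the plane have the approximation property?

\noindent
We show that the answer is no. If $k\ge 1$ and $U$ is a non empty open subset of $\mathbb{R}^d$, $d\ge 2$, then $W^{k,\infty}(U)$ fails even the compact approximation property. So does the space of Lipschitz functions on any normed space of dimension at least two.

\noindent
We also prove two compactness theorems which need no hypothesis on either couple. The complex method preserves compactness when the entropy numbers at the compact endpoint are $o(1/n)$. The method of Gustavsson and Peetre always preserves it.
\end{abstract}

\maketitle

\section{\label{intro}Introduction.}

Scalars are complex, although Sections \ref{space}--\ref{main} are equally valid over the reals. We write $\mathcal{B}_A$ for the closed unit ball of a Banach space $A$. A space has the \textbf{\textit{approximation property}} (AP) if its identity operator can be approximated, uniformly on each compact set, by operators of finite rank. If compact operators are allowed instead, we obtain the weaker \textbf{\textit{compact approximation property}} (CAP). Both properties pass to complemented subspaces.

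For an open set $U\subset\mathbb{R}^d$, we norm $W^{k,\infty}(U)$ by $\max_{|\gamma|\le k}\|\partial^\gamma u\|_\infty$. For a metric space $M$, we let $\Lip_0(M)$ be the space of Lipschitz functions vanishing at a base point.

We borrow some notation from Cwikel \cite{cw}. For Banach couples $\vec A$ and $\vec B$, the symbol $T:\vec A\overset{c,b}{\to}\vec B$ says that $T$ is compact from $A_0$ to $B_0$ and bounded from $A_1$ to $B_1$. The symbol $(*.*)\blacktriangleright\vec B$ says that, whatever $\vec A$ may be, each such $T$ is compact from $[A_0,A_1]_\theta$ to $[B_0,B_1]_\theta$ for all $\theta\in(0,1)$.

\smallskip
Calder\'on (\cite{ca}, Sections 9.6 and 10.4) obtained $(*.*)\blacktriangleright\vec B$ from an approximation condition. It asks for a net of operators, uniformly bounded on $B_0$ and on $B_1$, which have finite rank on $B_0$ and tend strongly to the identity there. Persson \cite{pe} used a variant in which the operators need not have finite rank but must map $B_0+B_1$ into $B_0\cap B_1$. The relation $(*.*)\blacktriangleright\vec B$ is also known for large classes of lattice couples \cite{cw}, and whenever $B_0$ is a UMD space (\cite{cr}, building on \cite{ck}). Approximation remains the tool in the recent work of Mar\'in \cite{marin} on lattices.

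\smallskip
The programme proposed in \cite{cw} is to pass from lattice couples to other range couples of $L^\infty$ type. The most familiar of these are couples of Sobolev spaces. On a finite measure space, conditional expectations verify Calder\'on's condition for $(L^\infty,L^p)$. Before we can ask for anything similar with $B_0=W^{1,\infty}$, we must know whether this space has the AP. As far as we know, this has not been decided for any domain of dimension greater than one, nor for $\Lip_0(\ell^2)$. For background on the two settings see \cite{pw} and \cite{go}.

\smallskip
Our main result, Theorem \ref{mainthm}, decides it. For all $k\ge1$ and $d\ge 2$ the space $W^{k,\infty}(U)$ fails the CAP, and so does $\Lip_0(X)$ for every normed space $X$ of dimension at least two. Thus these spaces join $B(H)$ (Szankowski \cite{sz}) among the classical spaces without the AP. The proof is explicit and elementary. We first show that a certain space of bounded martingales, which may move only at odd times, fails the CAP. We then find it as a complemented subspace of $W^{k,\infty}(U)$, by letting odd times oscillate in the variable $x_1$ and even times in $x_2$.

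\smallskip
The neighbouring positive results make this failure rather delicate. The space $BV(\mathbb{R}^d)$ has the bounded AP \cite{acpp}, and the natural predual of $\Lip_0(\mathbb{R}^d)$ has the metric AP \cite{gk}. The known negative results about Lipschitz functions arise from a defect of the predual, for a specially chosen metric space. This is so for the examples in \cite{gk} and \cite{goz}, which start from a Banach space without the AP. It is also so for the recent uniformly discrete space of \cite{oai}, whose free space has the AP but not the bounded AP (see also \cite{ma}). We use none of these constructions.

\smallskip
Several of our ingredients are borrowed. Testing operators against a sequence of normalized traces is Enflo's method \cite{en}. Comparing two long words by evaluating polynomials at a random point is a standard device of communication complexity \cite{kn}. The idea that a filtration can hide information from all its finite approximations was suggested by Vershik's non standard filtrations \cite{ve}. Building derivatives out of successive oscillations in different directions goes back at least to Ornstein \cite{or}.

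\smallskip
Since approximation is unavailable for these couples, we ask in Section \ref{further} what can be interpolated without it. We obtain two theorems for \textit{arbitrary} couples, one for the complex method under a condition on the rate of compactness, and one for the method of Gustavsson and Peetre under no condition at all.

\section{\label{space}A rather simple space without the compact approximation property.}

Let $\FF$ be the field with $32$ elements. We give $\FF^N$ the uniform probability and write $\EE$ for the average. A function on $\FF^N$ is an \textbf{\textit{increment at time}} $i$ if it depends only on the first $i$ coordinates, and its average over the $i$-th coordinate is zero for all values of the earlier ones. Let $\Odd(\FF^N)$ and $\Even(\FF^N)$ be the spans of the increments at odd and at even times respectively. Every function is uniquely the sum of a constant and of elements of these two spaces, and
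\begin{equation}\label{orth}
\EE(fg)=0\quad\text{for all }f\in\Odd(\FF^N),\ g\in\Even(\FF^N).
\end{equation}

Put $\Omega_0=\FF^2$ and $\Omega_{n+1}=\Omega_n^4\times\FF^2$. We write a point of $\Omega_0$ as $(a,b)$, and a point of $\Omega_{n+1}$ as
\[
\omega=(\omega^1,\omega^2,\omega^3,\omega^4,a,b).
\]
Reading the coordinates from left to right identifies $\Omega_n$ with $\FF^N$ for an even $N$. So $a$ occurs at an odd time and $b$ at an even time. Since each block $\omega^u$ has even length, we have the following rule, and the same rule for $\Even$:
\begin{equation}\label{rule}
f\in\Odd(\Omega_n)\ \Longrightarrow\ c(\omega^1,\dots,\omega^{u-1})f(\omega^u)\in\Odd(\Omega_{n+1})\text{ for every function }c.
\end{equation}

\begin{definition}
Let $\Omega$ be the disjoint union of the sets $\Omega_n$, $n\ge0$. Then $\ZZ$ is the space of bounded functions on $\Omega$ whose restriction to each $\Omega_n$ lies in $\Odd(\Omega_n)$, with the supremum norm.
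\end{definition}

\begin{theorem}\label{zthm}
There is a compact set $K\subset\ZZ$ such that $\sup_{f\in K}\|Tf-f\|\ge1$ for every compact operator $T:\ZZ\to\ZZ$.
\end{theorem}

The set $K$ will come from a function $h$ on $\Omega\times\Omega$ which is totally bounded in the sense of the abstract Arzel\`a-Ascoli-Schauder theorem of \cite{cw}. It will equal $1$ on the diagonal, be ``odd'' in its first variable, and be almost ``even'' in its second.

\smallskip
We first attach to each $\omega\in\Omega$ a polynomial $P_\omega$ over $\FF$ and a \textbf{\textit{label}} $Y(\omega)\in\FF^4$. If $\omega\in\Omega_0$, let $P_\omega(t)=t^{16}$. Otherwise let $P_\omega$ be the polynomial of degree at most $15$ whose coefficients are the sixteen entries of $(Y(\omega^1),\dots,Y(\omega^4))$. In both cases put
\[
Y(\omega)=\bigl(a,\,b,\,P_\omega(a),\,P_\omega(b)\bigr).
\]
Note that $P_\omega$ does not depend on $a$ or $b$.

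Two distinct polynomials $P,P'$ of degree at most $16$ agree on a set $D\subset\FF$ of density $p\le 1/2$. The function $\alpha_{P,P'}=(\mathbf 1_D-p)/(1-p)$ therefore has mean zero, equals $1$ on $D$, and has modulus at most $1$. We set $\alpha_{P,P}=0$. If the last two coordinates of $\omega$ are $a,b$ and those of $\eta$ are $a',b'$, we define
\[
\varphi(\omega,\eta)=\alpha_{P_\omega,P_\eta}(a)\,\alpha_{P_\omega,P_\eta}(b').
\]
Then $|\varphi|\le1$, and
\begin{equation}\label{peak}
\varphi(\omega,\eta)=1\quad\text{whenever }Y(\omega)=Y(\eta)\text{ and }P_\omega\ne P_\eta ,
\end{equation}
because in that case both $a$ and $b'$ belong to $D$.

Fix a function $\sigma:\FF\to\{-1,1\}$ of mean zero. For $\omega\in\Omega_n$ and $\eta\in\Omega_m$ we define three numbers $S$, $L$ and $h$ by induction on $\min(n,m)$.
\begin{itemize}
\item If $n=m=0$, then $S=L=\sigma(a)\sigma(a')$.
\item If exactly one of $n,m$ is $0$, then $S=L=0$.
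\item If $n,m\ge1$, let $E_u=1$ if $Y(\omega^v)=Y(\eta^v)$ for all $v<u$, and $E_u=0$ otherwise. Then
\[
S=\frac14\sum_{u=1}^4E_u\,h(\omega^u,\eta^u),\qquad L=\frac14\sum_{u=1}^4E_u\,L(\omega^u,\eta^u).
\]
\end{itemize}
In all three cases we put
\[
h(\omega,\eta)=S+(1-S)\varphi(\omega,\eta).
\]
Clearly $|L|\le 1$, and $L=0$ when $n\ne m$. We write $h_\eta=h(\cdot,\eta)$ and $L_\eta=L(\cdot,\eta)$.

\begin{lemma}\label{kernel}
(i) $h(\omega,\eta)=1$ whenever $Y(\omega)=Y(\eta)$, and $|1-h|\le3$ everywhere.

(ii) $\Omega$ is totally bounded for the semimetric $\rho(\eta,\zeta)=\sup_\omega|h(\omega,\eta)-h(\omega,\zeta)|$.

(iii) $h_\eta$ and $L_\eta$ belong to $\ZZ$ for every $\eta$.

(iv) For all $\omega$ and $m$, the function $\eta\mapsto h(\omega,\eta)-L(\omega,\eta)$ belongs to $\Even(\Omega_m)$.
\end{lemma}

\textit{Proof.} (i) We use induction on $\min(n,m)$. Suppose that $Y(\omega)=Y(\eta)$. If $P_\omega\ne P_\eta$, then $h=1$ by (\ref{peak}). If $P_\omega=P_\eta$, then either $n=m=0$, or $n,m\ge1$ and all four pairs of blocks have equal labels. In both cases $S=1$, so $h=1$.

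For the bound, note that $|1-h|\le2$ when $\min(n,m)=0$. Let $n,m\ge1$. If $P_\omega=P_\eta$, then $h=1$ as above. If not, let $u$ be the first index with $Y(\omega^u)\ne Y(\eta^u)$. The terms of $S$ before the $u$-th all equal $1/4$, and those after it vanish. Hence
\begin{equation}\label{rec}
1-h(\omega,\eta)=\frac{1-\varphi(\omega,\eta)}{4}\,\Bigl(4-u+\bigl(1-h(\omega^u,\eta^u)\bigr)\Bigr).
\end{equation}
By induction this has modulus at most $\frac24(3+3)=3$.

(ii) The point of (\ref{rec}) is that only \textit{one} of the four blocks survives, and it does so with a factor of modulus at most $1/2$. Define equivalence relations $\sim_r$ on $\Omega$ as follows. All points are equivalent for $\sim_0$. We write $\eta\sim_{r+1}\zeta$ if $\eta$ and $\zeta$ have the same last two coordinates and the same polynomial and, in case this polynomial is not $t^{16}$, also $\eta^u\sim_r\zeta^u$ for $u=1,\dots,4$. Each $\sim_r$ has finitely many classes, so it suffices to show that $\eta\sim_r\zeta$ implies $\rho(\eta,\zeta)\le6\cdot2^{-r}$.

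For $r=0$ this follows from (i). Let $\eta\sim_{r+1}\zeta$. If their polynomial is $t^{16}$, then $\eta=\zeta$. Otherwise fix $\omega$, and observe that $\varphi(\omega,\eta)=\varphi(\omega,\zeta)$. If $\omega\in\Omega_0$, or if $P_\omega=P_\eta$, then $h(\omega,\eta)=h(\omega,\zeta)$. In the remaining case (\ref{rec}) applies to $\eta$ and to $\zeta$ with the same $u$. It gives $|h(\omega,\eta)-h(\omega,\zeta)|\le\frac12\rho(\eta^u,\zeta^u)\le 6\cdot 2^{-r-1}$.

(iii) and (iv). If $n=m=0$, then $\varphi=0$ and $h=L=\sigma(a)\sigma(a')$, so both assertions are clear. In every other case $S$, $P_\omega$ and $P_\eta$ do not depend on $a,b,a',b'$. Therefore $(1-S)\varphi$ is an increment at the time of $a$ as a function of $\omega$, and an increment at the time of $b'$ as a function of $\eta$. If $\min(n,m)=0$ there is nothing more to check. If $n,m\ge1$, induction and (\ref{rule}) show that $S$ and $L$ lie in $\Odd(\Omega_n)$ as functions of $\omega$. They also show that
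\[
S-L=\frac14\sum_{u=1}^4 E_u\,(h-L)(\omega^u,\eta^u)
\]
lies in $\Even(\Omega_m)$ as a function of $\eta$. \qed

\smallskip
\textit{Proof of Theorem \ref{zthm}.} Let $K$ be the closure of $\{h_\eta:\eta\in\Omega\}$. By parts (ii) and (iii) of the lemma it is a compact subset of $\ZZ$. For a bounded operator $T$ on $\ZZ$ put
\[
\tau_n(T)=\EE_{\eta\in\Omega_n}\,(Th_\eta)(\eta).
\]
Since $h(\eta,\eta)=1$, we have $|\tau_n(T)-1|\le\sup_{f\in K}\|Tf-f\|$. So we need only show that $\tau_n(T)\to0$ when $T$ is compact.

First we replace $h$ by $L$. Choose a basis $(z_i)$ of $\Odd(\Omega_n)$, and write $(Tf)|_{\Omega_n}=\sum_i\lambda_i(f)z_i$ with $\lambda_i\in\ZZ^*$. By (\ref{orth}) and part (iv) of the lemma, the element $\EE_{\eta\in\Omega_n}z_i(\eta)(h_\eta-L_\eta)$ of $\ZZ$ vanishes at every point of $\Omega$. Applying $\lambda_i$ and summing over $i$, we obtain
\begin{equation}\label{tauL}
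\tau_n(T)=\EE_{\eta\in\Omega_n}\,(TL_\eta)(\eta).
\end{equation}

Next we unwind the definition of $L$. For a word $\ell=u_1\dots u_n$ in the letters $1,\dots,4$, let $\omega^\ell\in\Omega_0$ be the corresponding innermost block of $\omega\in\Omega_n$, and let $a_\ell(\omega)$ be its first coordinate. Let $\mathcal P_\ell$ be the partition of $\Omega_n$ according to the labels of the blocks
\[
\omega^{u_1\dots u_{j-1}v},\qquad 1\le j\le n,\quad v<u_j .
\]
There are $\nu(\ell)=\sum_j(u_j-1)$ such blocks. They occupy disjoint sets of coordinates, all preceding $a_\ell$. The label of a block determines its last two coordinates, so each cell $C\in\mathcal P_\ell$ has probability $|C|\le2^{-\nu(\ell)}$. The function $f_{\ell,C}=\mathbf 1_C\,\sigma(a_\ell)$, extended by zero outside $\Omega_n$, lies in the unit ball of $\ZZ$. If $C_\ell(\eta)$ denotes the cell containing $\eta$, then
\[
L_\eta=4^{-n}\sum_\ell\sigma(a_\ell(\eta))\,f_{\ell,C_\ell(\eta)}.
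\]
Thus (\ref{tauL}) gives
\begin{equation}\label{taubound}
|\tau_n(T)|\le4^{-n}\sum_\ell\sum_{C\in\mathcal P_\ell}|C|\,\|Tf_{\ell,C}\|.
\end{equation}

Now let $T$ be compact and $\epsilon>0$. Cover $T(\mathcal B_\ZZ)$ by finitely many sets of diameter at most $\epsilon/2$. Suppose that $f_1,\dots,f_r\in\mathcal B_\ZZ$ have disjoint supports, and that their images have norm greater than $\epsilon$ and lie in one of these sets. Then $\|T\|\ge\|T(f_1+\dots+f_r)\|\ge r\epsilon/2$. Hence there is a number $J$, independent of $n$ and $\ell$, such that $\|Tf_{\ell,C}\|>\epsilon$ for at most $J$ cells $C\in\mathcal P_\ell$. By (\ref{taubound}),
\[
|\tau_n(T)|\le\epsilon+J\|T\|\,4^{-n}\sum_\ell2^{-\nu(\ell)}=\epsilon+J\|T\|\Bigl(\frac{15}{32}\Bigr)^n .
\]
This proves that $\tau_n(T)\to0$. \qed

\section{\label{prelim}Preliminaries about oscillating functions.}

In this section we fix $k\ge1$, a bounded open cube $Q\subset\mathbb{R}^d$ with $d\ge2$, and an even number $N$. Functions on $\FF^N$ carry the supremum norm. Our aim is the following statement, whose constants depend on neither $N$ nor $Q$.

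\begin{proposition}\label{transfer}
There are linear maps $I:\Odd(\FF^N)\to C_c^\infty(Q)\subset W^{k,\infty}(Q)$ and $R:W^{k,\infty}(Q)\to\Odd(\FF^N)$ such that $RI$ is the identity, $\|I\|\le2$, $\|R\|\le6$, and $R$ annihilates constants.
\end{proposition}

Let $\mathbb T=\mathbb R/\mathbb Z$. By mollifying the indicators of $32$ equal arcs, we obtain smooth functions $\chi_s\ge0$ on $\mathbb T$, $s\in\FF$, with
\[
\sum_s\chi_s=1,\qquad\int\chi_s=\frac1{32},\qquad 32\int\chi_s^2\ge1-\frac1{8N}.
\]
The matrix $\bigl(32\int\chi_s\chi_{s'}\bigr)$ is symmetric and stochastic, and is within $1/(4N)$ of the identity as an operator on $\ell^\infty(\FF)$. Let $\Theta$ be its $N$-th tensor power. Then $\Theta$ maps $\Odd(\FF^N)$ into itself, and $\|\Theta-\mathrm{id}\|\le1/4$.

To each function $F$ on $\FF^N$ we associate the smooth function
\[
\widetilde F(t)=\sum_{\omega\in\FF^N} F(\omega)\prod_{i=1}^N\chi_{\omega_i}(t_i),\qquad t\in\mathbb T^N,
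\]
which satisfies $|\widetilde F|\le\|F\|$. For a large integer $M$ we set
\[
t(x)=(Mx_1,\ M^2x_2,\ M^3x_1,\ M^4x_2,\ \dots,\ M^Nx_2)\in\mathbb T^N .
\]
The constants in the symbols $O(\cdot)$ below may depend on everything except $M$ and the function $u$. If $H$ is continuous on $\mathbb T^N$ and $\psi\in L^1(Q)$, then
\begin{equation}\label{equi}
\lim_{M\to\infty}\int_Q\psi(x)H(t(x))\,dx=\int_Q\psi\int_{\mathbb T^N}H .
\end{equation}
Indeed, for characters this is the Riemann-Lebesgue lemma, and the general case follows by density.

\begin{lemma}\label{prim}
Let $F(\omega)=c(\omega_1,\dots,\omega_{i-1})\alpha(\omega_i)$, where $\alpha$ has mean zero, and let $\psi\in C_c^\infty(Q)$. Put $j=1$ if $i$ is odd and $j=2$ if $i$ is even. Then there is $v\in C_c^\infty(Q)$, depending on $M$, such that, uniformly on $Q$,
\[
\partial_j^kv=\psi\,\widetilde F(t(x))+O(1/M),
\]
while all other derivatives of $v$ of order at most $k$, including $v$ itself, are $O(1/M)$.
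\end{lemma}

\textit{Proof.} We have $\widetilde F(t)=\widetilde c(t_1,\dots,t_{i-1})\,\widetilde\alpha(t_i)$, where $\widetilde\alpha$ has mean zero. So there is a smooth function $G$ on $\mathbb T$ with $G^{(k)}=\widetilde\alpha$. Take
\[
v(x)=M^{-ik}\,\psi(x)\,\widetilde c(t_1(x),\dots,t_{i-1}(x))\,G(M^ix_j).
\]
A derivative which falls on the last factor contributes at most $M^i$. One which falls elsewhere contributes $O(M^{i-1})$. Hence the only term which is not $O(1/M)$ is the one in which $\partial_j$ falls $k$ times on $G$. \qed

\smallskip
\textit{Proof of Proposition \ref{transfer}.} Choose $\psi,\psi_1\in C_c^\infty(Q)$ with $\psi\ge0$, $\int\psi=1$, $0\le\psi_1\le1$, and $\psi_1=1$ on the support of $\psi$. Fix bases of $\Odd(\FF^N)$ and $\Even(\FF^N)$ consisting of real functions of the form considered in Lemma \ref{prim}.

Define $I$ on the first basis by means of that lemma, using $\psi_1$, and extend it linearly. Then $\|I\|\le1+O(1/M)$, and
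\begin{equation}\label{Iprop}
\partial_1^kIF=\psi_1\,\widetilde F(t(x))+O(1/M)\|F\|.
\end{equation}
For $u\in W^{k,\infty}(Q)$ and $\omega\in\FF^N$ put
\[
(R_0u)(\omega)=32^N\int_Q\partial_1^ku(x)\,\psi(x)\prod_{i=1}^N\chi_{\omega_i}(t_i(x))\,dx .
\]
By (\ref{equi}) we have $\|R_0\|\le1+o(1)$ as $M\to\infty$. By (\ref{equi}) and (\ref{Iprop}), $R_0I$ converges to the restriction of $\Theta$ to $\Odd(\FF^N)$.

We claim that the even part of $R_0u$ is negligible. Let $F$ belong to the basis of $\Even(\FF^N)$, and let $v$ be given by Lemma \ref{prim} for $F$ and $\psi$. Integrating by parts, we find that
\begin{align*}
\EE(F\,R_0u)=\int_Q\partial_1^ku\;\psi\,\widetilde F(t(x))\,dx&=\int_Q\partial_1^ku\;\partial_2^kv\,dx+O(1/M)\|u\|\\
&=\int_Q\partial_2^ku\;\partial_1^kv\,dx+O(1/M)\|u\|=O(1/M)\|u\|.
\end{align*}
So the component of $R_0u$ in $\Even(\FF^N)$ has norm $O(1/M)\|u\|$. Its constant component has norm at most $\|R_0u\|$.

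Let $R_1u$ be the component of $R_0u$ in $\Odd(\FF^N)$. It follows that $\|R_1\|\le2+o(1)$. Moreover $R_1I$ has the same limit as $R_0I$, since that limit takes its values in $\Odd(\FF^N)$. For large $M$ we therefore have $\|I\|\le2$, $\|R_1\|\le3$ and $\|R_1I-\mathrm{id}\|\le1/2$. It remains to put $R=(R_1I)^{-1}R_1$. \qed

\section{\label{main}The main result.}

\begin{theorem}\label{mainthm}
Let $k\ge1$, let $d\ge2$, and let $U$ be a non empty open subset of $\mathbb R^d$. Then $W^{k,\infty}(U)$ has a complemented subspace isomorphic to $\ZZ$. Consequently it fails the compact approximation property, and in particular it fails the approximation property.
\end{theorem}

Recall that a space has the \textbf{\textit{uniform approximation property}} if there are a constant $\lambda$ and a function $r$ such that any $n$ vectors are fixed by some operator of norm at most $\lambda$ and rank at most $r(n)$.

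\begin{corollary}\label{maincor}
Let $k$, $d$ and $U$ be as in Theorem \ref{mainthm}.

(i) If a metric space $M$ contains a bi-Lipschitz copy of $[0,1]^2$, then $\Lip_0(M)$ fails the CAP. This applies to every normed space and every Riemannian manifold of real dimension at least two, and in particular to $\mathbb R^2$ and $\ell^2$.

(ii) Some compact operator from a Banach space into $W^{k,\infty}(U)$ is not a norm limit of operators of finite rank.

(iii) No Banach couple with $B_0=W^{k,\infty}(U)$ satisfies Calder\'on's approximation condition. If $B_0$ is compactly embedded in $B_1$, then Persson's condition fails too.

(iv) If $Q\subset\mathbb R^d$ is a bounded open cube, then $C^k(\overline Q)$ fails the uniform approximation property.
\end{corollary}

\begin{remark}
The restrictions on $k$ and $d$ are necessary. The space $L^\infty$ has the AP, and $W^{k,\infty}$ of a bounded interval is isomorphic to it. Since $\Lip_0(\mathbb Z^2)$ is isomorphic to $\Lip_0(\mathbb R^2)$ \cite{ccd}, part (i) also shows that the space of double sequences with bounded first differences fails the CAP.
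\end{remark}

\textit{Proof of Theorem \ref{mainthm}.} Choose disjoint open cubes $Q_n$, $n\ge 0$, inside a closed ball contained in $U$. Let $I_n$ and $R_n$ be the maps given by Proposition \ref{transfer} for $Q_n$ and $\Odd(\Omega_n)$. For $f\in\ZZ$ put
\[
\mathcal If=\sum_nI_n(f|_{\Omega_n}).
\]
The terms have disjoint compact supports. So the partial sums have norm at most $2\|f\|$ in $W^{k,\infty}(U)$, and they converge in $L^1$ together with their derivatives of order at most $k$. Thus $\mathcal I:\ZZ\to W^{k,\infty}(U)$ has norm at most $2$.

Define $\mathcal R:W^{k,\infty}(U)\to\ZZ$ by $(\mathcal Ru)|_{\Omega_n}=R_n(u|_{Q_n})$. Then $\|\mathcal R\|\le6$ and $\mathcal{RI}$ is the identity, which proves the first assertion. If $T$ is a compact operator on $W^{k,\infty}(U)$, then Theorem \ref{zthm}, applied to $\mathcal RT\mathcal I$, shows that $\|Tu-u\|\ge1/6$ for some $u$ in the compact set $\mathcal I(K)$. \qed

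\smallskip
\textit{Proof of Corollary \ref{maincor}.} (i) Let $\iota:[0,1]^2\to M$ be a bi-Lipschitz embedding. Extend the two coordinates of $\iota^{-1}$ to Lipschitz functions on $M$ and truncate them. This gives a Lipschitz map $\pi:M\to[0,1]^2$ with $\pi\circ\iota=\mathrm{id}$. Take $\mathcal I$ and $\mathcal R$ for $W^{1,\infty}((0,1)^2)$, which is the space of Lipschitz functions on the square. Send $f\in\ZZ$ to $(\mathcal If)\circ\pi$ minus its value at the base point. Since $\mathcal R$ annihilates constants, $u\mapsto\mathcal R(u\circ\iota)$ is a bounded left inverse of this map. So $\ZZ$ is complemented in $\Lip_0(M)$.

(ii) By Grothendieck's theorem (\cite{lt}, Theorem 1.e.4), this is equivalent to the failure of the AP.

(iii) Each of the two conditions provides operators which approximate the identity of $B_0$ uniformly on a given compact set. In Calder\'on's condition they have finite rank. In Persson's they map $B_1$ boundedly into $B_0$, so they are compact on $B_0$ when the embedding is compact. Either way $B_0$ would have the CAP.

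(iv) Let $X=C^k(\overline Q)$. By Proposition \ref{transfer}, $\ZZ$ is complemented in $\ell^\infty(X)$. Suppose that $X$ has the uniform approximation property, and take a finite $\epsilon$-net in a compact subset of $\ell^\infty(X)$. Working in each coordinate separately, we obtain an operator of norm at most $\lambda$ which fixes the net and has rank at most some fixed $r$ in each coordinate. It moves the points of the compact set by at most $(1+\lambda)\epsilon$. It also factors through $\ell^\infty(\ell^\infty_r)=\ell^\infty$, which has the AP, so it can be approximated on the compact set by operators of finite rank. Thus $\ell^\infty(X)$ would have the AP, contradicting Theorem \ref{zthm}. \qed

\section{\label{further}Further results, for arbitrary couples.}

The two theorems of this section apply to all couples, including those of Corollary \ref{maincor} (iii). They are independent of Sections \ref{space}--\ref{main}.

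\subsection{The complex method, when compactness has a rate.}

For an operator $T:X\to Y$, let $e_n(T)$ be the infimum of the radii $r$ such that $2^{n-1}$ balls of radius $r$ cover $T(\mathcal B_X)$. The limit $\beta(T)=\lim_n e_n(T)$ vanishes exactly when $T$ is compact. Let $d_n(T)$ be the Kolmogorov numbers of $T$. We also need the \textbf{\textit{Grothendieck numbers}} (cf.\ \cite{pi})
\[
\Gamma_n(T)=\sup\left\{\bigl|\det(\langle Tx_i,y_j^*\rangle)_{i,j=1}^n\bigr|^{1/n}:\ x_i\in\mathcal B_X,\ y_j^*\in\mathcal B_{Y^*}\right\}.
\]
Two standard estimates, whose proofs are recalled in Section \ref{app}, are
\begin{equation}\label{gam}
\Gamma_n(T)\le2n\,e_n(T),\qquad\text{and}\qquad \sqrt n\,d_n(T)\to0\ \Longrightarrow\ \Gamma_n(T)\to0 .
\end{equation}

\begin{theorem}\label{rate}
Let $\vec A$ and $\vec B$ be arbitrary Banach couples and let $T:\vec A\to\vec B$ be bounded. Write $T_j$ for $T:A_j\to B_j$ and $T_\theta$ for $T:[A_0,A_1]_\theta\to[B_0,B_1]_\theta$. Then, for every $n$ and every $\theta\in(0,1)$,
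\[
\beta(T_\theta)\le\Gamma_n(T_0)^{1-\theta}\,(4\|T_1\|)^\theta\le4\,\bigl(n\,e_n(T_0)\bigr)^{1-\theta}\,\|T_1\|^\theta .
\]
In particular $T_\theta$ is compact if $\liminf_n n\,e_n(T_0)=0$, or if $d_n(T_0)=o(n^{-1/2})$.
\end{theorem}

\textit{Proof.} By (\ref{gam}) it suffices to prove the first inequality. Replacing each endpoint space by the closure in it of the intersection does not change the complex spaces and does not increase $\Gamma_n(T_0)$. So we may assume that both couples are regular. Fix positive numbers $M_j\ge\|T_j\|$ and $\Gamma\ge\Gamma_n(T_0)$, and let $0<\delta<\beta(T_\theta)$.

We use two facts from \cite{ca} (Sections 9.2 and 12.1). First, finite sums of functions $e^{sz^2+\lambda z}x$, with $s>0$, $\lambda\in\mathbb R$ and $x\in A_0\cap A_1$, are dense in $\mathcal F(\vec A)$. Second, the dual of $[B_0,B_1]_\theta$ is isometrically $[B_0^*,B_1^*]^\theta$.

The image of the unit ball under $T_\theta$ is not contained in the $\delta$-neighbourhood of any finite dimensional subspace. So we can choose inductively such finite sums $f_p$, with $\|f_p\|_{\mathcal F}\le1$, and functionals $y_p^*$ of norm less than $1$, for which
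\[
|\langle Tf_p(\theta),y_p^*\rangle|>\delta,\qquad\langle Tf_r(\theta),y_p^*\rangle=0\quad(r<p).
\]
By the duality theorem $y_p^*=G_p'(\theta)$, where $G_p$ is analytic with values in $B_0^*+B_1^*$, has at most linear growth, and has $1$-Lipschitz increments in $B_j^*$ on the line $\operatorname{Re}z=j$. Put $g_p(z)=(G_p(z+is_p)-G_p(z))/(is_p)$, and
\[
K_{rp}(z)=\langle Tf_r(z),g_p(z)\rangle .
\]
These functions are bounded and continuous on the strip $0\le\operatorname{Re}z\le1$ and analytic inside it, and $\|g_p(j+it)\|_{B_j^*}\le1$. If $s_p>0$ is small enough, then $|K_{pp}(\theta)|>\delta$ and $|K_{rp}(\theta)|<1/p$ for $r<p$.

Write $x=\operatorname{Re}z$. The three lines theorem gives $|K_{rp}(z)|\le\mu(x):=M_0^{1-x}M_1^x$. By Montel's theorem the triples $(K_{rp},K_{pr},K_{pp})$, $r<p$, lie in a compact metrizable space. Colour the pairs $r<p$ by finer and finer finite covers of this space, apply Ramsey's theorem, and diagonalize. After passing to a subsequence we may then assume that
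\[
K_{rp}\to\kappa_+,\qquad K_{pr}\to\kappa_-,\qquad K_{pp}\to\kappa\qquad(p>r\to\infty),
\]
locally uniformly in the open strip. We have $\kappa_+(\theta)=0$ and $|\kappa(\theta)|\ge\delta$.

Let $\Delta$ be the determinant of the $n\times n$ matrix which has $\kappa$ on the diagonal, $\kappa_+$ above it and $\kappa_-$ below it. Then $|\Delta(\theta)|\ge\delta^n$. We estimate $\Delta$ in two ways.

First, $\Delta$ is the limit as $p\to\infty$ of $\det(K_{p+i,p+j})_{i,j=1}^n$. These determinants are bounded by $\Gamma^n$ on the line $x=0$, and by $(\sqrt nM_1)^n$ on the line $x=1$, by Hadamard's inequality. Hence
\begin{equation}\label{left}
|\Delta(z)|^{1/n}\le\Gamma^{1-x}(\sqrt nM_1)^x .
\end{equation}
Second, subtract from each row of the limit matrix, except the last, the row below it. Each new row has at most two non zero entries, $\kappa-\kappa_-$ and $\kappa_+-\kappa$. Hadamard's inequality now gives
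\begin{equation}\label{right}
|\Delta(z)|\le\sqrt n\,(2\sqrt2)^{n-1}\mu(x)^n\le(4\mu(x))^n .
\end{equation}
Apply the three lines theorem to $\Delta$ on the strip $\epsilon\le x\le1-\epsilon$, using (\ref{left}) on the left edge and (\ref{right}) on the right edge. Letting $\epsilon\to0$, we obtain $\delta\le\Gamma^{1-\theta}(4M_1)^\theta$, as required. \qed

\subsection{The method of Gustavsson and Peetre.}

For a sequence $u=(u_k)_{k\in\mathbb Z}$ in $A_0\cap A_1$ and $j=0,1$, let $[u]_j$ be the supremum of $\|\sum\lambda_k2^{jk}u_k\|_{A_j}$ over all finite sums with $|\lambda_k|\le1$. The space $\langle\vec A,\theta\rangle$ of \cite{gp} consists of the elements $a=\sum_k2^{k\theta}u_k$ of $A_0+A_1$ for which $\max_j[u]_j$ is finite. It is normed by the infimum of this quantity. A shift of the index shows that
\begin{equation}\label{shift}
\Bigl\|\sum_k2^{k\theta}u_k\Bigr\|_{\langle\vec A,\theta\rangle}\le2\,[u]_0^{1-\theta}[u]_1^\theta .
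\end{equation}
Cwikel and Kalton \cite{ck} proved that every $T:\vec A\overset{c,b}{\to}\vec B$ maps $\langle\vec A,\theta\rangle$ compactly into a complex interpolation space of $\vec B$. We can take the smaller space $\langle\vec B,\theta\rangle$ as the range. The approximation which may fail in $B_0$ is carried out in $\ell^1$ instead.

\begin{theorem}\label{gpthm}
If $\vec A$ and $\vec B$ are arbitrary Banach couples and $T:\vec A\overset{c,b}{\to}\vec B$, then $T:\langle\vec A,\theta\rangle\to\langle\vec B,\theta\rangle$ is compact for every $\theta\in(0,1)$.
\end{theorem}

\textit{Proof.} We may suppose that $T$ has norm at most $1$ at both endpoints. Consider all sequences $u$ with $[u]_0,[u]_1\le1$. For each fixed $k$ the elements $Tu_k$ form a set which is totally bounded in $B_0$ and bounded in $B_1$. By (\ref{shift}) it is totally bounded in $\langle\vec B,\theta\rangle$. So it suffices to show that the parts $k>N$ and $k<-N$ of $\sum2^{k\theta}Tu_k$ tend to zero in that space, uniformly in $u$. Fix $\epsilon>0$.

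The finite sums $\sum_{k>N}\lambda_kTu_k$ with $|\lambda_k|\le1$ lie in a fixed compact subset of $B_0$, and have norm at most $2^{-N}$ in $B_1$. On that compact set the norms of $B_0$ and $B_0+B_1$ give the same topology. So for large $N$ these sums have norm at most $\epsilon$ in $B_0$. By (\ref{shift}) the part $k>N$ has norm at most $2\epsilon^{1-\theta}$.

From now on we suppose that $u_k=0$ for $k\ge-N$. By Schauder's theorem there is a contraction $V:A_0\to\ell^\infty_m$, for some $m$, with $\|Tx\|_{B_0}\le\epsilon\|x\|_{A_0}+\|Vx\|$ for all $x$. Partition the unit ball of $\ell^\infty_m$ into $r$ sets of diameter at most $\epsilon/m$. Choose a finite subset $D$ of $T(\mathcal B_{A_0}\cap A_1)$ which is $\epsilon/r$-dense in that set for the norm of $B_0$. These choices depend on neither $u$ nor $N$.

The numbers $w_k=\|Vu_k\|$ satisfy $\sum w_k\le m$. Divide the indices with $w_k>0$ into at most $r$ classes $J$, according to the set of the partition which contains $Vu_k/w_k$. In each class choose a finite subset $J'$ for which $w(J')=\sum_{k\in J'}w_k$ is at least half of $\sum_{k\in J}w_k$. Let $x_J=\sum_{k\in J'}u_k$, and choose $y_J\in D$ within $\epsilon/r$ of $Tx_J$. For $k\in J$ put
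\[
v_k=\frac{w_k}{w(J')}\,x_J,\qquad b_k=\frac{w_k}{w(J')}\,y_J ,
\]
and put $v_k=0$ and $b_k=0$ when $w_k=0$.

A finite sum $\sum\lambda_kv_k$ with $|\lambda_k|\le 1$ is a combination of the $u_k$ with coefficients of modulus at most $2$. Hence $[u-v]_0\le3$. Also $\|V(u_k-v_k)\|\le w_k\epsilon/m$. It follows that $[Tu-Tv]_0\le4\epsilon$, and so $[Tu-b]_0\le6\epsilon$. On the other hand,
\[
\sum_k\|b_k\|_{B_0\cap B_1}\le C:=2r\max_{y\in D}\|y\|_{B_0\cap B_1},
\]
so that $[b]_0\le C$ and $[b]_1\le2^{-N}C$. Applying (\ref{shift}) to $Tu-b$ and to $b$, we bound the norm of the part $k<-N$ by
\[
2(6\epsilon)^{1-\theta}(1+2^{-N}C)^\theta+2C\,2^{-N\theta}.
\]
Now let $N\to\infty$, and then $\epsilon\to0$. \qed

\subsection{What is not decided here?}

We have not determined whether $(*.*)\blacktriangleright(W^{k,\infty},B_1)$ holds for the usual choices of $B_1$. Corollary \ref{maincor} shows only that this cannot be proved by approximating the identity of $W^{k,\infty}$. Nor do we claim that the rates in Theorem \ref{rate} are the weakest which suffice, and this paper does not settle Calder\'on's problem for general couples and general compact operators.

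\section{\label{app}Appendix-Proofs of the two estimates (\ref{gam}).}

Let $H=(\langle Tx_i,y_j^*\rangle)$ be one of the matrices in the definition of $\Gamma_n(T)$.

\smallskip
\textit{Proof of the first estimate.} Let $\epsilon>e_n(T)$. The image under $H$ of the unit ball of $\ell^1_n$ is covered by $2^{n-1}$ polydiscs of radius $\epsilon$. That ball has volume $(2\pi)^n/(2n)!$, and $H$ multiplies volumes by $|\det H|^2$. Therefore $|\det H|^2\le(2n)!\,\epsilon^{2n}\le(2n\epsilon)^{2n}$. \qed

\smallskip
\textit{Proof of the second estimate.} Let $s_1\ge\dots\ge s_n$ be the singular values of $H$. For every $\epsilon>d_k(T)$, the entries of $H$ are within $\epsilon$ of those of a matrix of rank less than $k$. Hence $\sum_{j\ge k}s_j^2\le n^2d_k(T)^2$. Taking $k=\lceil j/2\rceil$, we obtain $s_j\le n\xi_j/j$, where $\xi_j=\sqrt{2j}\,d_{\lceil j/2\rceil}(T)\to0$. Since $n^n/n!\le e^n$, this gives $\Gamma_n(T)\le e\,(\xi_1\cdots\xi_n)^{1/n}\to0$. \qed

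\end{document}
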